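# Infinitely many nodal solutions of the six-dimensional Brezis–Nirenberg problem on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $-\Delta u=\lambda u+|u|u$ with Dirichlet conditions on a bounded domain of $\mathbb R^6$. We prove that there are infinitely many sign-changing solutions on every domain when $0<\lambda\le\frac23\lambda_1$, and on generic domains for each $\lambda>0$. No symmetry is assumed. The solutions blow up while $\lambda$ stays fixed.

## 1. Introduction

Let $\Omega\subset\mathbb R^6$ be a bounded domain of class $C^3$ with first Dirichlet eigenvalue $\lambda_1$, and let $\lambda>0$. We study
$$-\Delta u=\lambda u+f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad f(u)=|u|u. \tag{1}$$
Let $H=H^1_0(\Omega)$ with $\|u\|^2=\int|\nabla u|^2$. We write $|\cdot|_p$ for the $L^p(\Omega)$ norm and $\mathcal G=(-\Delta)^{-1}$ for the Dirichlet inverse. Set
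$$J(u)=\tfrac12\|u\|^2-\tfrac\lambda2|u|_2^2-\tfrac13|u|_3^3,\qquad \nabla J(u)=u-\mathcal G(\lambda u+f(u)).$$
A solution $u$ is *nondegenerate* if $-\Delta-\lambda-2|u|$ has trivial kernel in $H$. For $\lambda<\lambda_1$, a *ground state* is a positive minimizer of $J$ on the Nehari manifold $\{u\neq0:J'(u)u=0\}$. Ground states exist by [BN]. The bubbles
$$U_{t,\xi}(x)=\frac{24\,t}{(t+|x-\xi|^2)^2}$$
solve $-\Delta U=U^2$ in $\mathbb R^6$ and have energy $S_0=\frac16\int U_{1,0}^3$. Their projections are $PU_{t,\xi}=\mathcal G(U_{t,\xi}^2)$.

### Previous results

Pistoia and Vaira [PV] start from a nondegenerate solution $u_0$ at a parameter $\lambda_0$ with $\lambda_0=2\max u_0=2u_0(\xi_0)$. They assume $2v_0(\xi_0)\ne1$, where $v_0$ is the $\lambda$-derivative of the branch through $u_0$. For $\lambda$ on one side of $\lambda_0$ and close to it, they construct one sign-changing solution, of the form $u_0-PU_{t,\xi}+o(1)$.

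Li, Vaira, Wei and Wu [LVWW] remove the condition on $v_0$ and allow a fixed number of bubbles at distinct points. They still require nondegeneracy and $\lambda\to\lambda_0$. More recent work classifies one-bubble blow-up [HLWW], or constructs symmetric solutions as $\lambda\to0$ [PRV, Ra].

For the analogue of (1) in dimension $N$ at fixed $\lambda$, infinitely many solutions are known when $N\ge7$ [DS, SZ] and on certain symmetric domains [FJ, SWY]. On a general domain of $\mathbb R^6$, to my knowledge, only finitely many were known [CSS, CW, CSZ]. For example, [CW] gives four pairs when $\lambda<\lambda_1$. Whether there are infinitely many sign-changing solutions on general domains for $N\le6$ is Open Question 4 of [LVWW].

### New results

**Theorem A.** *For every $\Omega$ and every $\lambda\in(0,\frac23\lambda_1]$, problem (1) has a sequence of sign-changing solutions that is unbounded in $L^\infty$.*

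**Theorem B.** *Let $\lambda>0$ be arbitrary. The same conclusion holds if all solutions of (1) are nondegenerate and none satisfies $|u|_\infty=\lambda/2$. For each $\lambda>0$ and each bounded $C^3$ domain $\Omega_0$, this hypothesis holds on $(\mathrm{id}+\vartheta)(\Omega_0)$ for a residual set of small $\vartheta\in C^3(\overline{\Omega}_0,\mathbb R^6)$.*

Both follow from the next theorem. Consider two situations.

* **(N)** $\mathcal W=\{w\}$, where $w$ is a nondegenerate solution with $\max w>\lambda/2$.
* **(G)** $\lambda<\lambda_1$, $\mathcal W$ is the set of ground states, and $\max w>\lambda/2$ for every $w\in\mathcal W$. The ground states may be degenerate and non-isolated.

Let $c_*$ be the value of $J$ on $\mathcal W$.

**Theorem C.** *Assume (N) or (G). Along a sequence of integers $k\to\infty$, there are sign-changing solutions*
$$u_k=w_k-\sum_{i=1}^{j_k}PU_{t_{i,k},\xi_{i,k}}+\phi_k,\qquad 1\le j_k\le k,$$
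*of (1) with $\min u_k\to-\infty$. Here $\operatorname{dist}_{C^1}(w_k,\mathcal W)\to0$, the centres stay in a compact subset of $\Omega$, and*
$$\sum_it_{i,k}\le Ck^{-5/3},\qquad\|\phi_k\|\le Ck^{-3/2},\qquad 0<J(u_k)-c_*-j_kS_0\le Ck^{-3}.$$
*If $\lambda/2$ is a regular value of every $w\in\mathcal W$, then $j_k\to\infty$, and hence $J(u_k)\to\infty$.*

Under the hypotheses of [PV], the nondegenerate branch $w_\lambda$ through $u_0$ satisfies
$$2w_\lambda(\xi_0)-\lambda=(\lambda-\lambda_0)\big(2v_0(\xi_0)-1+o(1)\big).$$
So (N) holds for each $\lambda$ near $\lambda_0$ with $(\lambda-\lambda_0)(2v_0(\xi_0)-1)>0$, and we obtain infinitely many sign-changing solutions instead of one. This is the side of $\lambda_0$ found in [LVWW]. The opposite sign in the statement of [PV] appears to be a slip; compare their term $I_4$.

We do not prescribe $j_k$. We also do not settle the case of exceptional domains when $\lambda>\frac23\lambda_1$.

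### Method

A small negative bubble placed where $w>\lambda/2$ raises the energy by slightly more than $S_0$. However, $k$ equal bubbles on a segment interact so strongly that their total excess energy is $O(k^{-3})$. A linking argument turns these two facts into a critical level with excess in $(0,Ck^{-3}]$. To carry it out, we need a reduction that is uniform in $k$ and allows arbitrary positions and ratios of scales.

Several ideas come from earlier work. The number of bubbles serves as a parameter in the symmetric constructions of [WY, CWY, DMPP]. The use of interactions to lower the energy, and of weighted sums of the scale equations, goes back to [BC, Ba]. The term of order $t^{3/2}$ in the energy appears in [PV].

## 2. The background manifold

For $w\in H$, put $\Phi(w)=J(w)-c_*$ and $V_w=w-\nabla J(w)-\lambda/2$. Let $C_0^1$ denote the space of $C^1(\overline\Omega)$ functions vanishing on $\partial\Omega$.

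**Lemma 1.** *There exist a finite-dimensional $C^1$ manifold $M\subset C_0^1$ containing $\mathcal W$, a span $Y$ of finitely many Dirichlet eigenfunctions, subspaces $N_w\subset Y$ with $C^1$ dependence on $w\in M$, an open set $\omega\Subset\Omega$, and $\kappa_0,c_0>0$ with the following properties. Write $M_\kappa=\{w\in M:\Phi(w)\le\kappa\}$.*

1. *$\Phi\ge0$ on $M$, and $M_{\kappa_0}$ is compact. Within $M_{\kappa_0}$, both the zero set of $\Phi$ and the set of solutions equal $\mathcal W$.*
2. *For $w\in M_{\kappa_0}$, we have $\nabla J(w)\in N_w$ and $H=T_wM\oplus N_w^\perp$. The compression of $J''(w)$ to $N_w^\perp$ has a uniformly bounded inverse.*
3. *For $w\in M_{\kappa_0}$, the functions $V_w$ are uniformly bounded in $C^2(\overline\Omega)$. Moreover $w\ge c_0$ on $\overline\omega$, $V_w\le-c_0$ on $\partial\omega$, and $\max_\omega V_w\ge3c_0$.*

*Proof.* In case (N), take $M=\{w\}$, $Y=N_w=\{0\}$ and $\omega=\{w>\lambda/4\}$.

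In case (G), we have $c_*<S_0$ by [BN]. Hence $\mathcal W$ is compact in $H$, and also in $C_0^1$ by elliptic regularity. Choose $Y$ so large that $J''(w)\ge\frac12$ on $Y^\perp$ for all $w\in\mathcal W$. Put $N_w=Y\cap w^\perp$, so that $N_w^\perp=Y^\perp\oplus\mathbb Rw$.

For $w\in\mathcal W$, the form $J''(w)$ is coercive on the hyperplane $Y^\perp$ of $N_w^\perp$, while $J''(w)[w,w]=-\int w^3<0$. It is therefore nondegenerate on $N_w^\perp$. Thus the derivative at $w$ of
$$\Xi:C_0^1\to(Y^\perp\cap C_0^1)\times\mathbb R,\qquad \Xi(u)=\big(\Pi_{Y^\perp}\nabla J(u),\,J'(u)u\big),$$
restricts to an isomorphism on $N_w^\perp\cap C_0^1$. Let $M$ be the zero set of $\Xi$ in a small neighbourhood of $\mathcal W$. The implicit function theorem gives the manifold structure and property 2.

Since $M$ lies in the Nehari manifold, $\Phi\ge0$ on $M$, with equality exactly on $\mathcal W$. After shrinking $M$, the sets $M_\kappa$ are compact for small $\kappa$ and shrink to $\mathcal W$.

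By Hopf's lemma, functions near $\mathcal W$ in $C_0^1$ are positive. Solutions there are critical points of the polynomial functional obtained from $J$ by replacing $|u|^3$ with $u^3$, whose Hessian is Fredholm. By the Łojasiewicz–Simon inequality [Ch], such a functional is locally constant on its critical set. This gives property 1 for small $\kappa_0$.

Finally, $V_w=\mathcal G(\lambda w+f(w))-\lambda/2$ is bounded in $C^2$ by Schauder estimates. Take $\omega=\{\operatorname{dist}(\cdot,\partial\Omega)>d_0\}$ with $d_0$ small, and then decrease $\kappa_0$. ∎

## 3. Estimates for arbitrarily many bubbles

A *configuration* is a point $(w,t,\xi)\in M_{\kappa_0}\times(0,\infty)^k\times\overline\omega^{\,k}$. Write
$$U_i=U_{t_i,\xi_i},\quad P_i=PU_{t_i,\xi_i},\quad s=\sum U_i,\quad s_i=s-U_i,\quad\sigma=\sum P_i,\quad W=w-\sigma.$$
Let $I_{ij}=I_{ji}=\int_{\mathbb R^6}U_i^2U_j$, and set
$$m=\sum t_i,\quad T=\sum t_i^{3/2},\quad Q_i=\sum_{j\ne i}I_{ij},\quad Q=\sum_{i<j}I_{ij},\quad q_i=t_i+Q_i .$$
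A configuration is *admissible* if $km+Q<\varepsilon$, where $\varepsilon$ is a small constant. Sections 3–5 concern admissible configurations. **Neither $\varepsilon$ nor the constants in $\lesssim$ and $O(\cdot)$ depend on $k$.**

Hölder's inequality gives $m^{3/2}\le k^{1/2}T$, so $m^2\le\varepsilon^{1/2}T$. Consequently
$$\mathcal E:=m^2+mQ^{1/2}+\sum t_i^{7/4}+Q^{5/4}\lesssim\varepsilon^{1/4}(T+Q).\tag{2}$$

Let $D_{i0}=t_i\partial_{t_i}$, and let $D_{il}=t_i^{1/2}\partial_{\xi_i^l}$ for $1\le l\le6$. Any two of these operators satisfy $|DU_i|+|DD'U_i|\lesssim U_i$. By the maximum principle, in $\Omega$,
$$0\le P_i\le U_i,\qquad |P_i-U_i|+|D(P_i-U_i)|\lesssim t_i\lesssim U_i.\tag{3}$$
We also use the elementary bounds $\int_\Omega(U_i+U_i^2)\lesssim t_i$ and $|U_i|_{3/2}\lesssim t_i^{7/8}$.

**Lemma 2.** *Let $R_{ij}=t_i+t_j+|\xi_i-\xi_j|^2$ and $z_{ij}=t_it_j/R_{ij}^2$. For distinct $i,j,l$,*
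$$I_{ij}\asymp z_{ij},\qquad\int(U_iU_j)^{3/2}\lesssim I_{ij}^{5/4},\qquad\int U_iU_jU_l\lesssim(I_{ij}I_{il}I_{jl})^{1/2}.$$
*Moreover,*
$$D_{i0}I_{ij}=\gamma_{ij}I_{ij}\,(1-2t_i/R_{ij}),\tag{4}$$
*where $\gamma_{ij}\le1$ depends only on $z_{ij}$ and tends to $1$ as $z_{ij}\to0$. These statements do not require admissibility.*

*Proof.* Use the formula $X_1^{-A}X_2^{-B}=C\int_0^\infty r^{A-1}(rX_1+X_2)^{-6}dr$, valid for $A+B=6$. Integrating in $x$ and substituting $r=R_{ij}y/t_i$ gives
$$\int_{\mathbb R^6}U_i^{3-p}U_j^p=C_p\,z_{ij}^p\int_0^\infty\frac{y^{5-2p}\,dy}{(y^2+y+z_{ij})^3}.$$
For $p=1$, the last integral is a decreasing function $g(z)$ on $[0,\frac14]$ with $g(0)=\frac12$. By dominated convergence, $zg'(z)\to0$ as $z\to0$. This gives the first estimate and (4). For $p=\frac32$, the integral is $O(|\log z|)$, which gives the second estimate.

Inversion about $y_1$ and the Riesz composition formula give the star–triangle identity
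$$\int_{\mathbb R^6}\frac{dx}{|x-y_1|^4|x-y_2|^4|x-y_3|^4}=\frac C{|y_1-y_2|^2|y_2-y_3|^2|y_1-y_3|^2}.$$
Integrate it against $U_i^2(y_1)U_j^2(y_2)U_l^2(y_3)$ and use $U_i=c|\cdot|^{-4}*U_i^2$. By Cauchy–Schwarz, the right side is bounded by the product of the weighted $L^2$ norms of its three factors. Their squares are constant multiples of $I_{ij}$, $I_{jl}$ and $I_{il}$. ∎

Taking $U_{1,0}$ as the third bubble gives $\int_\Omega U_iU_j\lesssim(t_it_jI_{ij})^{1/2}$. Cauchy–Schwarz then yields
$$\int_\Omega U_is_i\lesssim(t_imQ_i)^{1/2},\qquad\sum_{\substack{j\ne l\\ j,l\ne i}}\int U_iU_jU_l\lesssim Q_iQ^{1/2},\qquad\int_\Omega U_i(1+s_i)^2\lesssim q_i.\tag{5}$$

Define uniformly bounded operators $A_i:H\to L^2(\Omega)$ by $A_0\phi=\phi$ and $A_i\phi=U_i^{1/2}\phi$ for $i\ge1$. Then $A_0^*=\mathcal G$ and $A_i^*g=\mathcal G(U_i^{1/2}g)$. For the extra index $0$, put $I_{0j}=I_{j0}=t_j$ and $q_0=m$. Thus $q_i=\sum_{j\ge0,\,j\ne i}I_{ij}$ and $\sum_{i\ge0}q_i\le2\varepsilon$.

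**Lemma 3.** *For distinct $i,j\ge0$, we have $\|A_iA_j^*\|\lesssim I_{ij}^{1/2}$. Moreover,*
$$\Big\|\sum_{i\ge0}A_i^*g_i\Big\|^2\lesssim\sum_{i\ge0}|g_i|_2^2,\qquad |A_i\mathcal G(\phi^2)|_2\lesssim\|\phi\|\,|A_i\phi|_2\quad(i\ge1).\tag{6}$$

*Proof.* The kernel of $\mathcal G$ lies between $0$ and $\Gamma(x-y)=c|x-y|^{-4}$. We use three cases of the Stein–Weiss inequality [SW] on $\mathbb R^6$:
$$\big\||x|^{-2}\Gamma*g\big\|_{L^2}\lesssim\|g\|_{L^2},\qquad\|\Gamma*g\|_{L^2}\lesssim\|g\|_{L^{6/5}},\qquad\big\||x|^{-2}\Gamma*g\big\|_{L^2}\lesssim\big\||x|^{-2}g\big\|_{L^{6/5}}.$$
Since $U_i^{1/2}\lesssim t_i^{1/2}|x-\xi_i|^{-2}$, the first gives $\|A_iA_0^*\|\lesssim t_i^{1/2}$.

Now let $i,j\ge1$ and $d=|\xi_i-\xi_j|$. By taking adjoints we may assume $t_i\le t_j$. If $d^2\le t_j$, then
$$\|A_iA_j^*\|\lesssim t_i^{1/2}\sup U_j^{1/2}\lesssim z_{ij}^{1/2}.$$
If $d^2>t_j$, split the kernel $U_i^{1/2}(x)\Gamma(x-y)U_j^{1/2}(y)$ into three parts.

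* Where $|y-\xi_j|\ge d/3$, we have $U_j^{1/2}\lesssim t_j^{1/2}d^{-2}$. This part has norm $\lesssim(t_it_j)^{1/2}d^{-2}\asymp z_{ij}^{1/2}$.
* The part where $|x-\xi_i|\ge d/3$ is symmetric.
* On the rest, $\Gamma\lesssim d^{-4}$. The Hilbert–Schmidt norm is $\lesssim d^{-4}(t_id^2\cdot t_jd^2)^{1/2}$, which is the same bound.

The first inequality in (6) follows by expanding the square, since $\sum_{i\ne j}I_{ij}\le2\varepsilon$.

For the second, note that $U_i^{1/2}(x)/U_i^{1/2}(y)\le1+|y-\xi_i|^2/|x-\xi_i|^2$. The last two Stein–Weiss inequalities then give
$$|A_i\mathcal G(\phi^2)|_2\lesssim|U_i^{1/2}\phi^2|_{6/5}\le|\phi|_3|A_i\phi|_2.\qquad∎$$

**Lemma 4.** *Let $e_*=\sum_iU_i(1+s_i)$ and $\rho=\|\mathcal Ge_*\|$. Then $\rho^2\lesssim\mathcal E$, and $|A_i\mathcal Ge_*|_2\lesssim\varepsilon^{1/8}q_i^{1/2}$ for $i\ge1$.*

*Proof.* Put $\tilde s_i=\sum_{j\ne i}U_j\mathbf 1_{\{U_j\le U_i\}}$. Then $e_*\le\sum_jU_j(1+2\tilde s_j)$. Since $\mathcal G$ has a positive kernel, it suffices to estimate this majorant. By Lemma 2 and (5),
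$$\int U_i\tilde s_i^2\lesssim\sum_{j\ne i}\int(U_iU_j)^{3/2}+Q_iQ^{1/2}\lesssim Q^{1/4}Q_i.$$
Lemma 3 therefore gives
$$\Big\|\mathcal G\sum U_i\tilde s_i\Big\|^2\lesssim Q^{5/4},\qquad\|\mathcal Gs\|^2\lesssim\sum t_i^{7/4}+\sum_{i\ne j}(I_{ij}t_it_j)^{1/2}\lesssim\mathcal E.$$
This proves the first claim. In the second, the term $j=i$ contributes $\lesssim t_i^{7/8}+Q^{1/8}Q_i^{1/2}$. The other terms contribute $\lesssim\sum_{j\ne i}I_{ij}^{1/2}q_j^{1/2}\lesssim(\varepsilon q_i)^{1/2}$. ∎

## 4. A reduction uniform in the number of bubbles

Put $Z_{il}=D_{il}P_i=\mathcal G(2U_iD_{il}U_i)$, and define
$$N_0=N_w,\qquad K_0\phi=\mathcal G\big((\lambda+2|w|)\phi\big),$$
$$N_i=\operatorname{span}\{Z_{i0},\dots,Z_{i6}\},\qquad K_i\phi=\mathcal G(2U_i\phi)\qquad(i\ge1).$$
Let $\Pi_i$ be the orthogonal projection onto $N_i$. As $t_i\to0$, the Gram matrix of $(Z_{il})_l$ tends to a positive diagonal matrix. Hence every $n\in N_i$ has the form $A_i^*g$ with $|g|_2\lesssim\|n\|$. The same holds for $i=0$, because $N_0\subset Y$.

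For each single $i\ge0$,
$$\|\psi\|+\|n\|\lesssim\|\psi-K_i\psi-n\|+\|\Pi_i\psi\|\qquad(\psi\in H,\ n\in N_i).\tag{7}$$
Indeed, (7) is equivalent to uniform invertibility of the compression of $\mathrm{Id}-K_i$ to $N_i^\perp$. For $i=0$, this is Lemma 1. For $i\ge1$, it is the standard one-bubble estimate. It follows by rescaling from the fact that the kernel of $-\Delta-2U_{1,0}$ in $D^{1,2}(\mathbb R^6)$ is spanned by the parameter derivatives of the bubble [Re, BE].

**Lemma 5.** *For each $g\in H$, there are unique $\phi\in\bigcap_{i\ge0}N_i^\perp$ and $n_i\in N_i$ with*
$$\phi-\sum_{i\ge0}K_i\phi=g+\sum_{i\ge0}n_i.\tag{8}$$
*With $\alpha_i=|A_i\phi|_2+\|n_i\|$, they satisfy*
$$\|\phi\|^2+\sum\alpha_i^2\lesssim\|g\|^2,\qquad\alpha_i\lesssim|A_ig|_2+q_i^{1/2}\|g\|.$$

*Proof.* Given a solution, set $\psi_i=K_i\phi+n_i$ and $r_i=\phi-\psi_i=g+\sum_{j\ne i}\psi_j$. Then
$$\psi_i-K_i\psi_i-n_i=K_ir_i,\qquad\Pi_i\psi_i=-\Pi_ir_i.$$
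Both right sides have norm $\lesssim|A_ir_i|_2$. So (7) gives $\alpha_i\lesssim|A_ir_i|_2$.

Also $\psi_j=A_j^*g_j$ with $|g_j|_2\lesssim\alpha_j$. By Lemma 3,
$$\alpha_i\lesssim|A_ig|_2+\sum_{j\ne i}I_{ij}^{1/2}\alpha_j\le|A_ig|_2+q_i^{1/2}\Big(\sum\alpha_j^2\Big)^{1/2}.$$
Square and sum over $i$. The dual form of (6) gives $\sum|A_ig|_2^2\lesssim\|g\|^2$, and the last term is absorbed because $\sum q_i\le2\varepsilon$. This proves both bounds on $\alpha_i$. The bound on $\phi=g+\sum\psi_i$ follows from (6).

Equation (8) together with the constraints is a Fredholm system of index zero. The estimates show that it is injective, so it is solvable. ∎

For $w\in\mathbb R$ and $\sigma\ge0$, define $\Theta$ by
$$\tfrac13|w-\sigma|^3=\tfrac13|w|^3-f(w)\sigma-w\sigma^2+\tfrac13\sigma^3+\Theta(w,\sigma).$$
Explicitly,
$$\Theta=\begin{cases}0,&w\le0,\\ 2w\sigma^2-\frac23\sigma^3,&\sigma\le w,\\ 2w^2\sigma-\frac23w^3,&0<w\le\sigma.\end{cases}$$
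For bounded $w$, we have $0\le\Theta\lesssim\min(\sigma,\sigma^2)$ and $0\le\Theta_\sigma\lesssim\min(1,\sigma)$, and $\Theta_\sigma$ is uniformly Lipschitz in $\sigma$. A direct computation gives
$$\nabla J(W)=\nabla J(w)-\mathcal Ge,\qquad e=\sum U_j^2-\sigma^2+(2w-\lambda)\sigma-\Theta_\sigma(w,\sigma).\tag{9}$$
By (3), $|e|\lesssim e_*$.

**Proposition 6.** *There is a $C^1$ map $(w,t,\xi)\mapsto\phi\in\bigcap N_i^\perp$ such that*
$$\nabla J(W+\phi)=\nabla J(w)+\sum_{i\ge0}n_i,\qquad n_i\in N_i,$$
*and*
$$\|\phi\|^2+\sum_{i\ge0}\alpha_i^2\lesssim\rho^2\lesssim\mathcal E,\qquad\alpha_i\lesssim\varepsilon^{1/8}q_i^{1/2}\quad(i\ge1).\tag{10}$$

*Proof.* The equation is (8) with $g=\mathcal G(e+b\phi+\mathcal R(\phi))$, where
$$b=2(|W|-|w|-s),\qquad\mathcal R(\phi)=f(W+\phi)-f(W)-2|W|\phi.$$
We have $|b|\lesssim\min(1,s)$, so $|b|_3\lesssim m^{1/3}$. Also
$$|\mathcal R(\phi)|\le\phi^2,\qquad|\mathcal R(\phi)-\mathcal R(\phi')|\le2(|\phi|+|\phi'|)|\phi-\phi'|.$$
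Lemma 5 and the contraction principle give a unique solution in a small ball of fixed radius, with $\|g\|\lesssim\rho$. It is $C^1$ in the parameters by the implicit function theorem, since $J\in C^2(H)$.

For $i\ge1$, Lemmas 3–5 give
$$\alpha_i\lesssim\varepsilon^{1/8}q_i^{1/2}+t_i^{1/2}\|\phi\|+\|\phi\|\alpha_i+q_i^{1/2}\rho.$$
Absorbing the third term proves (10). ∎

## 5. The reduced energy

Define $E(w,t,\xi)=J(W+\phi)-c_*-kS_0$, and put
$$a=\int_{\mathbb R^6}U_{1,0}^2,\qquad B_i=\int_{\mathbb R^6}\Theta\big(w(\xi_i),24|y|^{-4}\big)\,dy.$$
Since $w(\xi_i)\ge c_0$, we have $B_i\asymp1$.

**Proposition 7.** *Given $\theta>0$, the following hold for small $\varepsilon$, uniformly in $k$.*

**(a)** $\big|E-\Phi(w)-a\sum t_iV_w(\xi_i)+\sum B_it_i^{3/2}+Q\big|\le\theta(T+Q)$.

**(b)** $D_{i0}E=at_iV_w(\xi_i)-\frac32B_it_i^{3/2}-D_{i0}Q+r_i$, *where* $|r_i|\le\theta q_i$ *and* $\sum|r_i|\le\theta(T+Q)$.

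**(c)** $|D_{il}E|\lesssim q_i$ *for* $0\le l\le6$.

**(d)** $\|\nabla J(W+\phi)\|^2+\|\nabla J(w)+n_0\|^2\lesssim|d_wE|^2+\sum_{i,l}|D_{il}E|^2$.

*Proof.* **One-bubble integrals.** Taylor's formula and radial symmetry give
$$\int_\Omega V_wU_i^2=at_iV_w(\xi_i)+O(t_i^{7/4}),\qquad\int_\Omega2V_wU_iD_{i0}U_i=at_iV_w(\xi_i)+O(t_i^{7/4}).$$
Under the substitution $x=\xi_i+t_i^{1/4}y$, both $U_i$ and $D_{i0}U_i$ converge to $24|y|^{-4}$ as $t_i\to0$. Dominated convergence, with majorant $C\min(|y|^{-4},|y|^{-8})$, gives uniformly
$$\int_\Omega\Theta(w,U_i)=(B_i+o(1))t_i^{3/2},\qquad\int_\Omega\Theta_\sigma(w,U_i)D_{i0}U_i=(\tfrac32B_i+o(1))t_i^{3/2}.$$
The factor $\frac32$ comes from differentiating the identity $\int\Theta(w(\xi_i),24r|y|^{-4})dy=r^{3/2}B_i$ at $r=1$.

**Proof of (a).** Since $\nabla J(w)\perp\phi$, (9) and (10) give $J(W+\phi)=J(W)+O(\mathcal E)$. By the definition of $\Theta$,
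$$J(W)-J(w)=\int_\Omega\Big[\big(\tfrac\sigma2-\nabla J(w)\big)\sum U_i^2-\tfrac13\sigma^3+\big(w-\tfrac\lambda2\big)\sigma^2-\Theta(w,\sigma)\Big].$$
Replacing $\sigma$ by $s$ costs $O(m\int_\Omega(s+s^2))=O(m^2)$. Next,
$$\tfrac s2\sum U_i^2-\tfrac13s^3=\tfrac16\sum U_i^3-\tfrac12\sum_{i\ne j}U_i^2U_j-\tfrac13\sum_{i,j,l\text{ distinct}}U_iU_jU_l,$$
and
$$\Big|s^2-\sum U_i^2\Big|+\Big|\Theta(w,s)-\sum\Theta(w,U_i)\Big|\lesssim\sum U_is_i.$$
Using (5) and $\int_{\mathbb R^6\setminus\Omega}s^3\lesssim m^3$, we obtain
$$E=\Phi(w)+\sum_i\int_\Omega\big[V_wU_i^2-\Theta(w,U_i)\big]-Q+O(\mathcal E).$$
Now (2) and the one-bubble integrals give (a).

**Proof of (b) and (c).** Let $D=D_{il}$, $Z=Z_{il}$ and $u=W+\phi$. The spaces $N_j$ with $j\ne i$ do not depend on $(t_i,\xi_i)$, so $D\phi$ is orthogonal to them. Differentiating the constraint $\langle Z_{il'},\phi\rangle=0$ gives $|\langle Z_{il'},D\phi\rangle|\lesssim\int U_i^2|\phi|\lesssim\alpha_i$. Hence
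$$DE=-\langle\nabla J(u),Z\rangle+O(\alpha_i\|n_i\|).\tag{11}$$
Furthermore,
$$\langle\nabla J(u)-\nabla J(W),Z\rangle=\int\big[2U_iDU_i-(\lambda+2|W|)Z\big]\phi-\int\mathcal R(\phi)Z.$$
By (3), the bracket is $O(U_i(1+s_i))$ and $|Z|\lesssim U_i$. Therefore
$$|DE+\langle\nabla J(W),Z\rangle|\lesssim\int U_i(1+s_i)|\phi|+\alpha_i^2.$$
By (5) and (10), the right side is $\lesssim q_i^{1/2}\alpha_i+\alpha_i^2\lesssim\varepsilon^{1/8}q_i$. Its sum over $i$ is $\lesssim\int e_*|\phi|+\rho^2\lesssim\mathcal E$.

It remains to compute $-\langle\nabla J(W),Z\rangle=\int eZ-\int2\nabla J(w)\,U_iDU_i$. Replacing $Z$ by $DU_i$ costs $O(t_i\int e_*)=O(t_im)$. By (9),
$$e=-2U_is_i+(2w-\lambda)U_i-\Theta_\sigma(w,U_i)+O\Big(s_i+m+mU_i+\sum_{j\ne l;\ j,l\ne i}U_jU_l\Big).$$
Also $\int_\Omega2U_is_iDU_i=DQ+O(t_i^2m)$. Thus (5) gives
$$-\langle\nabla J(W),Z\rangle=\int_\Omega\big[2V_wU_i-\Theta_\sigma(w,U_i)\big]DU_i-DQ+O\big(t_im+(t_imQ_i)^{1/2}+Q_iQ^{1/2}\big).$$
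This last error is $\lesssim\varepsilon^{1/2}q_i$, and its sum over $i$ is $\lesssim\mathcal E$. Together with (2) and the one-bubble integrals, this proves (b). It also proves (c), because the integral is $O(t_i)$ and $|DQ|\lesssim Q_i$.

**Proof of (d).** Write $\nabla J(u)=\sum\hat n_i$, where $\hat n_0=\nabla J(w)+n_0$ and $\hat n_i=n_i$ for $i\ge1$. For a unit vector $v\in T_wM$, differentiating the constraints gives
$$d_wE[v]=\langle\nabla J(u),v\rangle+O(\|\phi\|\|\hat n_0\|).$$
Such vectors $v$ are uniformly bounded in $L^\infty$, so $|\langle\hat n_j,v\rangle|\lesssim t_j^{1/2}\|\hat n_j\|$ for $j\ge1$. By Lemma 1, $\|\hat n_0\|\lesssim\sup_v\langle\hat n_0,v\rangle$. (In case (N), $\hat n_0=0$.) By Lemma 3, $|\langle\hat n_j,Z_{il}\rangle|\lesssim I_{ij}^{1/2}\|\hat n_j\|$ for $j\ne i$.

Combining these facts with (11), we get for all $i\ge0$
$$\|\hat n_i\|\lesssim d_i+\rho\|\hat n_i\|+q_i^{1/2}\Big(\sum\|\hat n_j\|^2\Big)^{1/2},$$
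where $d_0=|d_wE|$ and $d_i=\sum_l|D_{il}E|$. Square, sum and absorb the last two terms. Then (6) gives (d). ∎

We now fix the constants, in the following order.

1. Choose $\theta\le\frac1{100}$ with $\theta<ac_0$ and $8\theta\le\inf B_i$.
2. Choose $\varepsilon<S_0$ so that Proposition 7 holds, and so that $z_{ij}^{1/2}\le\theta$ and $\gamma_{ij}\ge1-\theta$ on admissible configurations.
3. Put $\kappa=\min(\kappa_0/2,\varepsilon/8)$.

By Proposition 7(a),
$$a\sum t_iV_w(\xi_i)-C(T+Q)\le E\le\Phi(w)+Cm-\tfrac12Q.\tag{12}$$

## 6. The linking argument

For large $k$, the set
$$\mathcal X=\big\{(w,t,\xi)\in M_\kappa\times(0,\infty)^k\times\overline\omega^{\,k}:\ m\le2k^{-3/2},\ Q\le\varepsilon/2\big\}$$
consists of admissible configurations. On $\mathcal X$, consider the penalized function
$$F=E-\chi(m),\qquad\chi(m)=(k^{3/2}m-1)_+^2.$$
By (12), for large $k$,
$$F<0\quad\text{wherever } m=2k^{-3/2}\text{ or }Q=\varepsilon/2.\tag{13}$$
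Define the slope of $F$ by
$$|\partial F|=(\kappa-\Phi(w))|d_wF|+\sum_i|D_{i0}F|+\sum_i\operatorname{dist}(\xi_i,\partial\omega)|\nabla_{\xi_i}F|.$$

By Lemma 1, there are disjoint closed balls $\mathcal B_\beta=\overline B(p_\beta,r_0)\subset\omega$, $1\le\beta\le n$, such that $\max_\beta\min_{\mathcal B_\beta}V_w\ge2c_0$ for every $w\in M_\kappa$. Choose continuous positive functions $\psi_\beta$ on $M_\kappa$ with
$$\sum_\beta\psi_\beta=1,\qquad\sum_\beta\psi_\beta(w)\min_{\mathcal B_\beta}V_w\ge c_0.\tag{14}$$
For example, take $\psi_\beta$ proportional to $\exp(L\min_{\mathcal B_\beta}V_w)$ with $L$ large. These choices do not depend on $k$.

**Proposition 8.** *There is a constant $C_1$ such that, for each large multiple $k$ of $n$, there exist $c_k>0$ and a sequence in $\mathcal X$ along which*
$$c_k\le F\le C_1k^{-3},\qquad|\partial F|\to0.$$

*Proof.* Write $k=nh$, and label the bubbles by pairs $(\beta,j)$ with $1\le\beta\le n$ and $1\le j\le h$.

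**A set on which $F$ is positive.** For $\mu>0$, define $\Psi:\mathcal X\to\mathbb R^{n(h+6)}$ by
$$\Psi=\Big(\sum_jt_{\beta j}-\mu\psi_\beta(w),\ \ \xi_{\beta1}-p_\beta,\ \ \big(|\xi_{\beta j}-\xi_{\beta1}|-\tfrac{j-1}hr_0\big)_{j=2}^h\Big)_{\beta=1}^n.$$
On $\Psi^{-1}(0)$, we have $m=\mu$ and $\xi_{\beta j}\in\mathcal B_\beta$. The centres are separated by a distance independent of $\mu$, so $Q\le C_k\mu^2$. Also $T\le\mu^{3/2}$. By (12) and (14), we can fix $\mu<k^{-3/2}$ so small that $C_k\mu^2<\varepsilon/2$ and
$$F\ge\tfrac12ac_0\mu=:2c_k\quad\text{on }\Psi^{-1}(0).\tag{15}$$

**A family on which $F$ is small.** Fix $w_*\in\mathcal W$ and a unit vector $\mathbf e\in\mathbb R^6$. To a parameter $\pi=(\tau_\beta,y_\beta,r_{\beta2},\dots,r_{\beta h})_\beta\in\mathbb R^{n(h+6)}$, associate the configuration $\iota(\pi)$ given by
$$w=w_*,\qquad t_{\beta j}=\tau_\beta,\qquad\xi_{\beta j}=y_\beta+r_{\beta j}\mathbf e,\qquad\text{where } r_{\beta1}=0.$$
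For $\tau_0>0$, let $\mathcal P$ be the bounded open set of parameters satisfying
$$\tau_\beta>\tau_0,\quad0<r_{\beta2}<\dots<r_{\beta h},\quad\xi_{\beta j}\in\omega,\quad m<2k^{-3/2},\quad Q<\varepsilon/2.$$
Two identical bubbles have interaction $6S_0>\varepsilon$, so the $r_{\beta j}$ remain strictly ordered on $\overline{\mathcal P}$. By (13), each point of $\partial\mathcal P$ therefore satisfies at least one of the following:
$$\text{some }\tau_\beta=\tau_0;\qquad\text{some }\xi_{\beta j}\in\partial\omega;\qquad F\circ\iota<0.\tag{16}$$
The map $\Psi\circ\iota$ is the restriction of an invertible affine map. Its zero lies in $\mathcal P$ when $h\tau_0<\mu\min\psi_\beta$. In that case, $\deg(\Psi\circ\iota,\mathcal P,0)=\pm1$.

On $\overline{\mathcal P}$ we have $\sqrt{\tau_\beta}\lesssim1/h$, and the gaps in each group add up to at most $\operatorname{diam}\Omega$. Lemma 2 and Jensen's inequality give
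$$Q\gtrsim\sum_\beta\sum_{j<h}\frac{\tau_\beta^2}{(\sqrt{\tau_\beta}+r_{\beta,j+1}-r_{\beta j})^4}\gtrsim h^5\sum_\beta\tau_\beta^2.$$
By (12),
$$F\circ\iota\le\sum_\beta(Ch\tau_\beta-ch^5\tau_\beta^2)\le C_1k^{-3},\tag{17}$$
where $C_1$ is independent of $k$ and $\tau_0$.

**Deformation.** Suppose that $|\partial F|\ge2\delta>0$ on $\Sigma=\{c_k\le F\le C_1k^{-3}\}$. Give $M$ a compatible smooth structure. A partition of unity produces a locally Lipschitz vector field of the form
$$\dot w=(\kappa-\Phi(w))v_0,\qquad\dot t_i=t_iv_i,\qquad\dot\xi_i=\operatorname{dist}(\xi_i,\partial\omega)v_i',$$
with $\|v_0\|,|v_i|,|v_i'|\le1$. We can arrange that it vanishes where $F\le0$, that $\dot F\le0$ everywhere, and that $\dot F\le-\delta$ on $\Sigma$.

By (13) and the form of the field, its flow $\varphi_r$ exists for all $r\ge0$ and preserves $\mathcal X$. The flow fixes any centre lying on $\partial\omega$, and it changes each $\log t_i$ at speed at most one.

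Let $r_*=C_1k^{-3}/\delta$, and choose $\tau_0$ with $h\tau_0e^{r_*}<\mu\min\psi_\beta$. In each case of (16), $\Psi\circ\varphi_r\circ\iota\ne0$ for $0\le r\le r_*$. Indeed, in the first case $\sum_jt_{\beta j}$ stays below $\mu\psi_\beta$. In the second, a centre stays on $\partial\omega$. In the third, $F$ stays negative.

By homotopy invariance of the degree, $\varphi_{r_*}(\iota(\mathcal P))$ meets $\Psi^{-1}(0)$. But (17) and the choice of $r_*$ give $F<c_k$ on $\varphi_{r_*}(\iota(\mathcal P))$. This contradicts (15). ∎

## 7. Construction of the solutions

Fix a large multiple $k$ of $n$, and take the sequence from Proposition 8. In this section, $o(1)$ refers to this sequence, with $k$ fixed.

After relabelling and passing to a subsequence, we may assume that $t_1\le\dots\le t_k$, that $w$, $t_i$ and $\xi_i$ converge, and that $F\to\eta_k\in(0,C_1k^{-3}]$. Let $\mathcal S$ be the set of indices $i$ with $\lim t_i>0$.

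Since $D_{i0}F\to0$ and $\chi'\ge0$, Proposition 7(b) gives
$$D_{i0}Q-\theta Q_i\le(aV_w(\xi_i)+\theta)t_i+o(1).\tag{18}$$

**Step 1: $q_i\to0$ for $i\notin\mathcal S$.** These indices form an initial segment, and we argue by induction on $i$. For $j<i$, the induction hypothesis gives $I_{ij}\to0$. For $j>i$, we have $t_i/R_{ij}\le z_{ij}^{1/2}\le\theta$. Hence (4) gives
$$D_{i0}Q\ge(1-3\theta)Q_i+o(1).\tag{19}$$
Together with (18), this shows $Q_i\to0$.

**Step 2: (19) also holds for $i\in\mathcal S$.** Divide (18) by $t_i$ and sum over $\mathcal S$. We have
$$\frac1{t_i}+\frac1{t_j}-\frac4{R_{ij}}\ge(1-2z_{ij}^{1/2})\Big(\frac1{t_i}+\frac1{t_j}\Big).$$
So (4) and Step 1 give
$$\sum_{i<j,\ i,j\in\mathcal S}I_{ij}\Big(\frac1{t_i}+\frac1{t_j}\Big)\lesssim k+o(1).$$
For distinct $i,j\in\mathcal S$, it follows that eventually
$$(t_i/R_{ij})^2=t_i\,z_{ij}/t_j\lesssim km\lesssim k^{-1/2}.$$
Thus $t_i/R_{ij}\le\theta$ when $k$ is large, and (4) gives (19).

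Combining (18) and (19), we obtain for $i\in\mathcal S$
$$Q_i\lesssim t_i+o(1),\qquad\lim aV_w(\xi_i)\ge-\theta>-ac_0.\tag{20}$$
By Lemma 1, these centres do not converge to $\partial\omega$.

**Step 3: the penalization is inactive.** By Proposition 7(a) and (b),
$$F-\sum_iD_{i0}F\ge\Phi(w)+\tfrac12\sum B_it_i^{3/2}+\Big(\sum_iD_{i0}Q-Q\Big)+(m\chi'-\chi)-2\theta(T+Q).$$
Here $m\chi'-\chi\ge0$, and (19) gives $\sum_iD_{i0}Q\ge2(1-3\theta)Q+o(1)$. Hence, eventually,
$$\Phi(w)+T+Q\lesssim k^{-3},\qquad m\le k^{1/3}T^{2/3}\lesssim k^{-5/3}.\tag{21}$$
For large $k$, it follows that $\Phi(w)<\kappa/2$ and $m<k^{-3/2}$. So $F=E$ near our configurations, and $d_wE\to0$.

All the derivatives $D_{il}E$ also tend to zero. For $i\in\mathcal S$, this follows from Step 2 and $|\partial F|\to0$. For $i\notin\mathcal S$, it follows from Step 1 and Proposition 7(c).

By Proposition 7(d), $\nabla J(W+\phi)\to0$. The sequence $W+\phi$ is bounded in $H$, so a subsequence converges weakly to a solution $u_k$ of (1).

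**Step 4: the remainder converges strongly.** Let $\phi_k$ be the weak limit of $\phi$, and test (8) with $d=\phi-\phi_k$. The terms are handled as follows.

* We have $|\langle K_i\phi+n_i,d\rangle|\lesssim\alpha_i|A_id|_2$. For $i\in\mathcal S\cup\{0\}$, this tends to zero because $d\to0$ in $L^2$. For the other indices, $\alpha_i\to0$ by (10).
* By Step 1 and Lemma 2, $e_*$ is the sum of a bounded function and a term tending to zero in $L^{3/2}$. So $\int ed\to0$. Also $\int b\phi d\to0$, since $b$ is bounded.
* We have $\int|\mathcal R(\phi)d|\le2|d|_3^3+2\int\phi_k^2|d|=2|d|_3^3+o(1)$.

Thus $\|d\|^2\lesssim\|d\|^3+o(1)$. Since $\|d\|$ is small, $d\to0$ in $H$.

**Step 5: conclusion.** Let $w_k=\lim w$ and $j_k=|\mathcal S|$. Then $u_k$ has the form stated in Theorem C, and
$$W+\phi=u_k-\sum_{i\notin\mathcal S}P_i+o(1)\quad\text{in }H.$$
The bubbles in this sum converge weakly to zero, and their mutual interactions tend to zero. By the Brezis–Lieb lemma, $J(W+\phi)\to J(u_k)+(k-j_k)S_0$. Hence
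$$J(u_k)=c_*+j_kS_0+\eta_k.$$
If $j_k=0$, then $\mathcal E\to0$, so $u_k=w_k$. This would be a solution in $M_\kappa$ with $\Phi=\eta_k>0$, contrary to Lemma 1. So $j_k\ge1$.

The bounds in Theorem C, and the convergence of $w_k$ to $\mathcal W$, follow from (2), (10) and (21).

Now let $k\to\infty$. Since $|u_k-w_k|_1\to0$, the function $u_k$ is positive somewhere for large $k$. For $i\in\mathcal S$, we have $u_k^-\ge P_i-|w_k|-|\phi_k|$. So the $L^3$ norm of $u_k^-$ on the shrinking ball $B(\xi_i,\sqrt{t_i})$ stays bounded below, and therefore $\min u_k\to-\infty$.

This proves Theorem C except for its last assertion, which is proved in §8.1.

**Proof of Theorem A.** Test the equation for a ground state $w$ with the first eigenfunction $e_1>0$:
$$(\lambda_1-\lambda)\int we_1=\int w^2e_1<\max w\int we_1.$$
If $\lambda\le\frac23\lambda_1$, this gives $\max w>\lambda_1-\lambda\ge\lambda/2$. So (G) holds, and Theorem C applies. ∎

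## 8. Large energies and arbitrary $\lambda$

Both remaining results use a local Pohozaev identity. Let $w$ solve (1), and let $u$ solve (1) with $f$ replaced by $\tilde f$. Here $\tilde f$ is either $f$ or one of the truncations in §8.2, and $\tilde F$ is its primitive vanishing at $0$. Set
$$v=u-w,\qquad\Lambda=\tilde f(u)-f(w)-2|w|v,\qquad X=x-p',$$
where $p'\in\mathbb R^6$ is arbitrary. Then $-\Delta v=G_v(x,v)$, where
$$G=\tfrac\lambda2v^2+\tilde F(w+v)-\tfrac13|w|^3-f(w)v.$$
One computes
$$\nabla_xG=\Lambda\nabla w,\qquad6G-2vG_v=\lambda v^2+2w\Lambda+6\tilde F(u)-2u\tilde f(u).$$
Let $\zeta$ be a cutoff function. Multiplying the equation for $v$ by $\zeta(X\cdot\nabla v+2v)$ gives
$$\begin{aligned}&\int_\Omega\zeta\big[\lambda v^2+(2w+X\cdot\nabla w)\Lambda+6\tilde F(u)-2u\tilde f(u)\big]\\&\qquad=\tfrac12\int_{\partial\Omega}\zeta(\partial_\nu v)^2X\cdot\nu+O_\zeta\Big(\int_{\Omega\cap\operatorname{supp}\nabla\zeta}\big(|\nabla v|^2+v^2+|v|^3\big)\Big).\end{aligned}\tag{22}$$

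### 8.1. The last assertion of Theorem C

Suppose that $j_k$ is bounded along a subsequence. From now on, $m$, $Q$ and $\sigma$ refer to the $j_k$ bubbles of $u_k$, and $k\to\infty$.

By (20), $Q\lesssim m$, so $\mathcal E=o(m)$. By (10) and Proposition 7(d),
$$\|\phi_k\|^2+\|\nabla J(w_k)\|^2=o(m).$$
We may assume that $w_k\to w_\infty\in\mathcal W$ and that the centres converge. For some limit point $p$, the bubbles tending to $p$ satisfy $m_p:=\sum t_i\ge cm$. Choose $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $p$ and to $0$ near the other limit points.

Apply (22) with $\tilde f=f$, $w=w_k$ and $v=-\sigma+\phi_k$. Since $w_k$ need not be an exact solution, the equation for $v$ has the extra source term $\Delta(\nabla J(w_k))\in Y$. After an integration by parts, it contributes $O(\|\nabla J(w_k)\|\,|v|_1)=o(m)$. The right side of (22) is also $o(m)$, because $|\sigma|+|\nabla\sigma|\lesssim m$ on $\operatorname{supp}\nabla\zeta$.

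Next, $\Lambda=f(v)+O(\min(|v|,v^2))$. Since $j_k$ is bounded,
$$\int\min(|v|,v^2)\le C\big(T+|\phi_k|_2^2\big)=o(m).$$
By (3) and (5), both $v^2$ and $-\Lambda$ therefore equal $\sum U_i^2+o(m)$ in $L^1$. So (22) becomes
$$am_p\big[\lambda-2w_\infty(p)-(p-p')\cdot\nabla w_\infty(p)\big]=o(m).$$
Since $p'$ is arbitrary, $w_\infty(p)=\lambda/2$ and $\nabla w_\infty(p)=0$. Thus $\lambda/2$ is a critical value of $w_\infty$. This completes the proof of Theorem C. ∎

### 8.2. The first assertion of Theorem B

If some solution has $|w|_\infty>\lambda/2$, then $w$ or $-w$ satisfies (N), and we are done. Suppose instead that every solution has $|w|_\infty<\lambda/2$. The solution set is then compact. It is discrete by nondegeneracy, so it is finite. We derive a contradiction by subcritical approximation, following the strategy of [DS].

Let $f_n(r)=r\min(|r|,\sqrt{n|r|})$, with primitive $F_n$ and associated functional $J_n$. Then
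$$F_n\ge F_1,\qquad\tfrac52F_n(r)\le rf_n(r)\le3F_n(r).$$
Each $J_n$ is even and satisfies the Palais–Smale condition. It has a positive lower bound on a small sphere in the closed span of the eigenfunctions with eigenvalue above $\lambda$. On each finite-dimensional subspace, $J_n\le J_1$ and $J_1$ is bounded above.

For each $j$, the symmetric mountain pass theorem [BBF] therefore gives $j$ pairs of nonzero critical points with $J_n\le C_j$, where $C_j$ is independent of $n$. These points are bounded in $H$ uniformly in $n$, because $J_n(u)\ge\frac1{10}\int uf_n(u)$ at a critical point.

Take $j$ larger than the number of solutions of (1). We obtain critical points $u_n$ of $J_n$ that do not solve (1). A subsequence converges weakly to a solution $w$ of (1).

We have $|\Delta u_n|\le(\lambda+|u_n|)|u_n|$, and $u_n$ is bounded in $L^3$. Moser iteration applies wherever the local $L^3$ norm is small. Hence $u_n\to w$ locally uniformly on $\overline\Omega\setminus\mathcal C$, for some finite set $\mathcal C$.

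Let $v=u_n-w$ and $d=|v|_2^2>0$. We claim that $|\Lambda|\le v^2$ when $n\ge5|w|_\infty$. Where $|u_n|\le n$, this is Taylor's formula. Where $u_n>n$, the bounds $nu_n\le f_n(u_n)\le f(u_n)$ give $0\le\Lambda\le v^2$. The case $u_n<-n$ is symmetric.

Now $(-\Delta-\lambda-2|w|)v=\Lambda$, and the inverse of this operator is bounded on $L^\infty$. By duality, $|v|_1\le Cd$. On compact subsets of $\overline\Omega\setminus\mathcal C$, it follows that $\int(v^2+|v|^3)=o(d)$. Caccioppoli's inequality then gives $\int|\nabla v|^2=o(d)$ there.

A subsequence of the probability measures $v^2dx/d$ therefore converges to a measure with an atom at some $p\in\mathcal C$. Fix a small $r>0$, and take $\zeta\ge0$ supported in $B(p,2r)$ and equal to $1$ on $B(p,r)$. Choose $p'=p$ if $p\in\Omega$, and $p'=p+r\nu(p)$ if $p\in\partial\Omega$.

Then $\zeta X\cdot\nu\le0$ on $\partial\Omega$, so the right side of (22) is at most $o(d)$. The left side is at least
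$$\big(\lambda-2|w|_\infty-3r|\nabla w|_\infty\big)\int\zeta v^2\ge cd.$$
This is a contradiction. ∎

### 8.3. Genericity

We follow the method of [ST]. Pull (1) back from $(\mathrm{id}+\vartheta)(\Omega_0)$ to $\Omega_0$. This gives a $C^1$ map of $(\vartheta,u)$, with $u\in W^{2,7}\cap H_0^1$ and values in $L^7$. It is Fredholm of index zero in $u$.

Consider a zero with $u\ne0$, and take the corresponding domain as the reference domain. Put $L=\Delta+\lambda+2|u|$. The derivative of the map is
$$(\dot\vartheta,\dot u)\mapsto L(\dot u-\dot\vartheta\cdot\nabla u).$$
If $\psi$ annihilates its range, then $\psi\in\ker L$ and
$$\int_{\partial\Omega}(\dot\vartheta\cdot\nu)\,\partial_\nu u\,\partial_\nu\psi=0\quad\text{for all }\dot\vartheta.$$
By unique continuation, $\partial_\nu u\ne0$ on a dense open subset of $\partial\Omega$. Hence $\partial_\nu\psi=0$, and unique continuation gives $\psi=0$. The derivative is thus onto.

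By the Sard–Smale theorem, all nonzero solutions are nondegenerate for a residual set of $\vartheta$. The zero solution is nondegenerate when $\lambda$ is not an eigenvalue. This condition is open, and dilations show that it is dense.

Next consider the set of $\vartheta$ for which all solutions with $|u|_\infty\le\lambda/2$ are nondegenerate. It is dense by the above, and open by compactness. Locally on this set, those solutions lie on finitely many $C^1$ branches $u_\vartheta$ of nondegenerate solutions. It suffices to show that, on each branch, the closed condition $|u_\vartheta|_\infty=\lambda/2$ has empty interior.

Suppose $|u(\xi)|=|u|_\infty=\lambda/2$. The shape derivative $u'$ solves $Lu'=0$ with boundary value $-\dot\vartheta\cdot\nabla u$. Let $G_\xi$ be the Green function of $-L$ with pole $\xi$. Then
$$u'(\xi)=\int_{\partial\Omega}(\dot\vartheta\cdot\nu)\,\partial_\nu u\,\partial_\nu G_\xi.$$
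By unique continuation in $\Omega\setminus\{\xi\}$, we have $\partial_\nu G_\xi\not\equiv0$. So $u'(\xi)\ne0$ for some $\dot\vartheta$, and arbitrarily small deformations give $|u_\vartheta|_\infty>\lambda/2$. This completes the proof of Theorem B. ∎
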